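\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\GW}{\operatorname{GW}}

\begin{document}

\title{Bending without breaking}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct closed symplectic manifolds in which holomorphic curves of a given genus are forced to move in families of arbitrarily large dimension, and yet never degenerate. The symplectic form vanishes on $\pi_2$, so there are no rational curves. The families carry non-zero Gromov--Witten invariants, so they exist for every tame almost complex structure. There are examples in every genus $g\ge 1$ and every dimension $2n\ge 8$. In particular, Mori's bend and break lemma has no general symplectic counterpart, even for maps from a fixed Riemann surface with any number of values fixed.

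The method is a geometric transition from open to closed curves which creates no exceptional spheres. It combines the wall crossing at elliptic nodes, which underlies the skein valued curve counts of Ekholm and Shende, with a higher dimensional Luttinger surgery.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

A curve in a projective manifold cannot move very much without producing rational curves. Mori's bend and break lemma says that if a map from a fixed curve deforms while the image of one point is held fixed, then a sphere must eventually bubble off. Using the Frobenius morphism, Mori deduced that a projective manifold contains a rational curve as soon as it contains any curve on which $c_1$ is positive \cite{Mori79,Mori82}. This is the starting point of the minimal model program.

Ruan proposed a symplectic version of that program, in which the curves to be considered are those detected by Gromov--Witten invariants \cite{Ruan,LiRuan}. One then wants to know whether Mori's results hold for such curves. In a $2n$-manifold, the space of genus $g$ curves in a class $A$ has expected real dimension
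\begin{equation}\label{eq:vdim}
2(n-3)(1-g)+2c_1(A).
\end{equation}
Thus, in a projective manifold with $n\ge 3$ and no rational curves, no moduli space of non-constant curves of positive expected dimension can carry a non-zero invariant. For symplectic $4$-manifolds, Mori's conclusion follows from Seiberg--Witten theory: a non-zero invariant with $c_1(A)>0$ forces the manifold to be non-minimal, rational, or ruled, see \cite{Taubes,MSsurvey}. In higher dimensions, Wu has recently constructed aspherical symplectic manifolds of positive first Chern degree \cite{Wu}. That is a condition on cohomology classes, and does not by itself provide curves.

Here we show that symplectic curves can bend as much as one likes without breaking.

\begin{theorem}\label{thm:main}
Let $n\ge 4$ and $g\ge 1$, and let $h\ge 2$ be even. There is a closed connected symplectic $2n$-manifold $(X,\omega)$, with $[\omega]$ integral and zero on $\pi_2(X)$, and a class $A\in H_2(X)$ with
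\[
\omega(A)=1,\qquad c_1(A)=(n-3)\left(g-1+\tfrac h2\right),
\]
such that the following hold.
\begin{enumerate}
\item For every $\omega$-tame $J$, every unmarked genus $g$ stable $J$-holomorphic map in class $A$ is simple and has smooth domain.
\item There are classes $\gamma_1,\dots,\gamma_h\in H^{n-1}(X;\Q)$ for which $\GW_{g,A}(\gamma_1,\dots,\gamma_h)$ is an odd integer.
\item $X$ is diffeomorphic to a smooth subvariety of an abelian variety.
\end{enumerate}
\end{theorem}

The expected dimension \eqref{eq:vdim} is here $(n-3)h$, which is unbounded for fixed $n$ and $g$. By (1), for generic $J$ the moduli space is a closed oriented manifold of this dimension, and the invariant in (2) is an ordinary intersection number. Since $\omega$ vanishes on $\pi_2(X)$, no tame $J$ admits a non-constant holomorphic sphere.

The dimension can be taken to exceed that of the moduli space of domains. We then contradict the conclusion of the bend and break lemma itself, and for all almost complex structures at once.

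\begin{corollary}\label{cor:bend}
Let $n\ge 4$ and $g,k,d\ge 1$. There is a closed symplectic $2n$-manifold $(X,\omega)$ with $\omega|_{\pi_2(X)}=0$, and a class $A\ne 0$, with the following property. For every tame $J$ there are a Riemann surface $S$ of genus $g$, distinct points $\zeta_1,\dots,\zeta_k\in S$, and points $x_1,\dots,x_k\in X$, such that
\[
\{u\colon S\to X \ : \ \bar\partial_J u=0,\ u_*[S]=A,\ u(\zeta_i)=x_i \text{ for all } i\}
\]
is compact and has covering dimension at least $d$.
\end{corollary}

Theorem \ref{thm:main} and Corollary \ref{cor:bend} are proved in Section \ref{sec:main}.

The closed curves in $X$ come from a single rigid curve with $h$ boundary components on a Lagrangian. The mechanism is taken from the work of Ekholm and Shende on Calabi--Yau $3$-folds \cite{SOB,bare}. In their theory, the loss of a curve whose boundary shrinks to a point is balanced by a change in the linking number between another curve and the Lagrangian. They also showed how stretching near a Lagrangian sphere removes all boundaries from it, which explains the conifold transition. We use the same two ideas when $n>3$, where the exchange of a boundary for a linking number changes the dimension of the moduli space. In place of the conifold transition we use a surgery due to Luttinger \cite{Luttinger}, Borrelli \cite{Borrelli}, and, in all dimensions, Nemirovski \cite{Nemirovski}. To pass from a local model to a closed manifold we refine the constructions of symplectic caps in \cite{LiscaMatic,ConwayEtnyre,Lazarev}.

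\begin{remark}
Two related questions are not settled here. First, we obtain nothing in dimension six, where our construction gives $c_1(A)=0$. Second, for suitable $J$ our curves fill only a small part of $X$. We do not know whether, for $n\ge 3$, a non-zero invariant of positive genus with a point constraint forces rational curves.
\end{remark}

\section{Where the moduli come from}\label{sec:idea}

We begin with an outline of the construction. Nothing in this section is used in the proofs.

\subsection{Shrinking a boundary}
Curves with boundary on a Lagrangian $L^n$ have expected dimension $(n-3)\chi+\mu$, where $\chi$ is the Euler characteristic of the domain and $\mu$ is the Maslov index. Filling in a boundary circle, within the same relative homology class, therefore raises the dimension by $n-3$.

Suppose that $L=\partial C$ for an $(n+1)$-chain $C$. Asking a curve to meet $C$ lowers the dimension by $n-3$. As $J$ varies, a curve with boundary on $L$ can disappear when that boundary shrinks to a point. A curve meeting $C$ can disappear when the intersection point reaches $\partial C$. These two events are the same, so the sum of the two counts is constant.

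Suppose now that the Weinstein neighborhood of $L$ is large compared with the area of the curves. Then for some $J$ no curve reaches $L$, and the sum is a count of closed curves only. In this way a rigid curve with $h$ boundary components forces a family of closed curves of dimension $(n-3)h$.

\subsection{Turning the chain into a cycle}
The count of closed curves meeting $C$ is not a Gromov--Witten invariant, since $C$ has boundary. But the curves stay away from $L$, so we are free to change the manifold there. When $L=S^1\times S^{n-1}$, a neighborhood of $L$ can be cut out and glued back so that a suitable $C$ closes up to a cycle. The piece that is glued in is exact, so no rational curves appear.

\subsection{The remaining difficulties}
We need a rigid curve of positive genus whose area is much smaller than every other scale in the problem. For $n>3$, rigidity requires a normal bundle of positive Maslov index, and tubular neighborhoods in positive bundles are usually no larger than the area of the curve. We avoid this by starting from a flat bundle of maximal Euler number (Section \ref{sec:model}). We also need to close up the local model so that no spheres are added and the chains $C$ extend (Section \ref{sec:caps}).

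\section{A rigid curve with boundary}\label{sec:model}

In this section we construct a compact manifold $W$ with symplectic forms $\omega_\epsilon$, and a Lagrangian $L\subset W$ which bounds exactly one holomorphic curve of area of order $\epsilon$.

\subsection{Notation}
Fix $n,g,h$ as in Theorem \ref{thm:main} and write $m=n-1\ge 3$. Let $\Sigma$ be a compact oriented surface of genus $g$ with boundary circles $\partial_1\Sigma,\dots,\partial_h\Sigma$, and put $\chi=2-2g-h<0$.

Enlarge $\Sigma$ to a surface $\Sigma^+$ by attaching annuli, and choose coordinates $(s,p)\in\R/\Z\times[-2,3]$ around each $\partial_i\Sigma$ in which $\Sigma=\{p\le 0\}$ and $\partial\Sigma^+=\{p=3\}$. We call the set $\{p\ge -1\}$ the $i$-th \emph{collar}. Fix an area form $\eta$ and a compatible complex structure $j$ on $\Sigma^+$, such that on the coordinate annuli $\eta=dp\wedge ds$ and $p+is$ is holomorphic. Put $a=\int_\Sigma\eta$. Let $\widehat\Sigma$ be the closed surface obtained from $\Sigma$ by collapsing each boundary circle to a point.

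A \emph{curve} is a non-constant holomorphic map from a compact connected Riemann surface, with boundary (possibly empty) on the Lagrangian under discussion. We use the monotonicity lemma in the following form \cite[Section 4]{Sikorav}. Given a tame pair $(\omega,J)$ and a compact set $Q$ in the interior of the target, there is $\hbar>0$ such that every curve meeting $Q$ has area at least $\hbar$. The constant depends only on the data in a chosen neighborhood of $Q$, and can be kept fixed under small changes of $(\omega,J)$ there.

\subsection{The normal bundle}
We start from the flat bundles that realize equality in Milnor's inequality \cite{Milnor}.

\begin{lemma}\label{l:flat}
There is a flat symplectic $\R^2$-bundle $E\to\Sigma^+$ whose holonomy around each $\partial_i\Sigma$ has distinct positive eigenvalues, and a field of eigenlines $\Lambda\subset E|_{\partial\Sigma}$, with Maslov index $\mu(E|_\Sigma,\Lambda)=-\chi$.
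\end{lemma}

\begin{proof}
Give $\Sigma$ a hyperbolic metric with geodesic boundary. Since $\pi_1(\Sigma)$ is free, the holonomy lifts to $\mathrm{SL}_2(\R)$ and defines a flat bundle $E$. Choose an eigenline $\Lambda$ over each boundary circle.

The Maslov index is the Euler number of the circle bundle $\P(E)$ relative to the section $\Lambda$. Sending a unit vector to the endpoint of its geodesic ray in the hyperbolic plane identifies the unit tangent bundle of $\Sigma$ with $\P(E)$. Under this identification $\Lambda$ is tangent to $\partial\Sigma$. Hence $\mu=\pm\chi$, and we obtain the sign we want by choosing the sign of the symplectic form on $E$.

The number of circles over which $\Lambda$ is non-orientable is congruent to $\mu$ modulo $2$, so it is even. We can therefore make all eigenvalues positive by tensoring $E$ with a flat real line bundle with holonomy $\pm1$. This does not change $\P(E)$.
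\end{proof}

Over the $i$-th coordinate annulus, trivialize $E$ by symplectic coordinates $(x,y)$ such that $\Lambda=\{y=0\}$ and $(e^{-\ell_is}x,e^{\ell_is}y)$ are flat coordinates, for some $\ell_i\in\R$. Choose a compatible complex structure on the fibers of $E$ which is standard in these trivializations.

We work on the total space of $\pi\colon E^{\oplus m}\to\Sigma^+$, and write $z=(x,y)\in\R^m\times\R^m$ for a point in a fiber and $|z|$ for its norm. The expression $\lambda_0=\frac12(x\cdot dy-y\cdot dx)$, taken in flat coordinates, defines a global $1$-form $\alpha_0$. In the trivialization over the $i$-th annulus,
\[
\alpha_0=\lambda_0+\ell_i\,(x\cdot y)\,ds.
\]

Let $H$ be a $1$-form on $\Sigma^+$ with values in quadratic forms on $E$. Summing over the $m$ summands, we regard $H$ as a $1$-form on $E^{\oplus m}$. For $\sigma>0$ put $\alpha=\alpha_0+\sigma H$. The $d\alpha$-orthogonal complement of the fibers is a linear connection, and we call it the horizontal distribution. The restriction of $d\alpha$ to it is $R\,\pi^*\eta$, where $R$ is a quadratic form on each fiber.

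\begin{lemma}\label{l:positive}
We can choose $H$ and $\sigma$ so that $H=p|z|^2ds$ over the collars and $R$ is positive definite everywhere.
\end{lemma}

\begin{proof}
Write $H=H_1dt_1+H_2dt_2$ in a local flat trivialization. Then
\[
R\,\eta=\sigma\,d^\nabla H\pm\sigma^2\{H_1,H_2\}\,dt_1\wedge dt_2,
\]
where $d^\nabla$ is the flat exterior derivative. So it suffices to solve $d^\nabla H=|z|^2\eta$ and take $\sigma$ small.

The form $p|z|^2ds$ solves this equation on the coordinate annuli. The obstruction to extending the solution from the collars lies in $H^2_c(\Sigma_0;\operatorname{Sym}^2E^*)$, where $\Sigma_0$ is the complement of the collars. By Poincar\'e duality this is the space of coinvariants of the holonomy. It vanishes, because a non-elementary Fuchsian group acts irreducibly on $\operatorname{Sym}^2\R^2$.
\end{proof}

\subsection{The local model}\label{ssec:W}
Let $b(p)$ be a smooth function with $b=0$ for $p\le 1$ and $b'>0$ for $p>1$. On $N=\{|z|\le 1\}\subset E^{\oplus m}$ put
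\[
\lambda=\alpha+b(p)\,ds,\qquad \omega_0=d\lambda.
\]
The horizontal part of $\omega_0$ is $(R+b')\eta$. So $\omega_0$ is symplectic away from
\[
\Delta=\{z=0\}\setminus\{p>1\}.
\]
Its Liouville vector field is $\frac12z\partial_z$ outside $\{p>1\}$, and over the collars it is
\[
\tfrac12z\partial_z+\frac{b(p)}{\sigma|z|^2+b'(p)}\,\partial_p.
\]
This field points outward along $\{|z|=1\}$ and along $\{p=3\}$. After rounding corners, $N$ has convex contact boundary.

The form $\lambda$ vanishes on the submanifolds
\[
L_i^0=\{p=0,\ y=0\}\cong S^1\times D^m,\qquad i=1,\dots,h,
\]
so their boundaries are Legendrian. Embed $S^1\times D^m$ in a ball inside $S^1\times S^m$, and let $P$ be the complement of its interior. Attach to $N$ a generalized Weinstein handle $D^*P$ along a small neighborhood of each $\partial L_i^0$, as in \cite[Section 2]{EGL}, and call the result $W$. The form $\lambda$ extends to $W$, and $\omega_0=d\lambda$ is symplectic on $W\setminus\Delta$. The boundary $(Y,\xi)$ of $W$ is a convex contact boundary. Moreover $W$ contains disjoint closed Lagrangians
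\[
L_i=L_i^0\cup P\cong S^1\times S^m,\qquad L=L_1\sqcup\dots\sqcup L_h.
\]
Let $W_i$ be the union of the $i$-th handle with the part of $N$ over the $i$-th collar. The $W_i$ are disjoint, and up to corners $W_i$ is a tubular neighborhood of $L_i$. Since $L_i$ is parallelizable, $W_i\cong L_i\times D^n$.

We next give $\Delta$ a small area. Let $\kappa=\kappa(|z|)\in[0,1]$ equal $1$ for $|z|\le\frac12$ and $0$ for $|z|\ge\frac34$. Let $\varrho(p)$ equal $1$ for $|p|\le\frac12$ and have support in $(-1,1)$. The closed form
\[
\tilde\eta=\pi^*\eta-d\bigl((1-\kappa)\,\varrho(p)\,p\,ds\bigr)
\]
equals $d(\kappa\,p\,ds)$ on $\{|p|\le\frac12\}$. It therefore vanishes on $L_i^0$ and extends by zero over the handles. Put
\[
\omega_\epsilon=\omega_0+\epsilon\tilde\eta.
\]
For all small $\epsilon>0$ this is a symplectic form on $W$, and $L$ is Lagrangian. The number $\epsilon$ will be the last constant that we choose, and all statements below are for sufficiently small $\epsilon$.

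We identify $\Sigma$ with the zero section over it. Then $W$ deformation retracts to $\Sigma\cup L$. Since $H_2(L)=0$ and $\partial_i\Sigma$ is contractible in $L_i$,
\[
H_2(W)\cong H_2(W,L)\cong H_2(\Sigma,\partial\Sigma)=\Z.
\]
We call the corresponding integer the \emph{degree} of a class. It is the degree of the image class under the map $q\colon W\to\widehat\Sigma$ which is induced by $\pi$ over $\Sigma$ and is locally constant elsewhere. We record three consequences.
\begin{itemize}
\item A class of degree $d$ has area $d\,\epsilon a$.
\item A curve of degree one has genus at least $g$.
\item The class of degree one has Maslov index
\begin{equation}\label{eq:maslov}
2\chi+m\,\mu(E,\Lambda)=-(n-3)\chi.
\end{equation}
\end{itemize}

\subsection{Uniqueness of the curve}\label{ssec:unique}
On $N$, let $J_0$ be the sum of the fiberwise complex structure and the horizontal lift of $j$. Extend it over the handles compatibly with $\omega_0$. It is compatible with $\omega_\epsilon$ on $\{|z|\le\frac12\}$, and tames $\omega_\epsilon$ elsewhere.

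Fix a collar neighborhood $\mathcal N$ of $\partial W$ disjoint from $L\cup\Delta$, and let $W^\circ\subset W$ be the region inside the middle hypersurface of $\mathcal N$. Fix also an open disk $U\subset\Sigma$ disjoint from the collars.

\begin{definition}
An $\omega_\epsilon$-tame almost complex structure $J$ on $W$ is \emph{admissible} if $\pi$ is $(J,j)$-holomorphic over $U$, and $J|_{\mathcal N}$ lies in a fixed small neighborhood of $J_0|_{\mathcal N}$.
\end{definition}

By monotonicity, for admissible $J$ no curve of degree one meets $\partial W^\circ$. We only consider curves contained in $W^\circ$.

\begin{proposition}\label{p:unique}
The zero section $\Sigma$ is the only $J_0$-holomorphic curve of degree one in $W^\circ$. It is transversely cut out, of index zero.
\end{proposition}

\begin{proof}
Let $u\colon S\to W^\circ$ be such a curve. Away from $\Delta$, the pairs $(\omega_\epsilon,J_0)$ converge to a tame pair as $\epsilon\to0$. The area of $u$ is $\epsilon a$, so by monotonicity $u$ lies in the subset of $N$ where $|z|<\frac14$ and, over the collars, $p<2$.

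Thus $\pi\circ u$ is holomorphic. The number of preimages of a point, counted with multiplicity, is locally constant on $\Sigma^+\setminus\partial\Sigma$. It is one on the interior of $\Sigma$, and it is zero on $\{p>0\}$ because it is zero on $\{p>2\}$. By the open mapping theorem, $\pi\circ u$ is an isomorphism $S\to\Sigma$. So $u$ is a holomorphic section over $\Sigma$ with boundary in $\bigsqcup L_i^0$.

For any such section, splitting $du$ into vertical and horizontal parts gives $u^*d\alpha\ge R(u)\,\eta$ pointwise. Since $\alpha$ vanishes on $L_i^0$,
\[
\int_\Sigma R(u)\,\eta\le\int_\Sigma u^*d\alpha=\int_{\partial\Sigma}u^*\alpha=0.
\]
By Lemma \ref{l:positive}, $u=0$.

The equation for holomorphic sections is linear, and is the equation for the kernel of the normal Cauchy--Riemann operator of $\Sigma$. So this operator is injective. Its index is $m(\chi+\mu(E,\Lambda))=0$, so it is also surjective.
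\end{proof}

\section{Surgery}\label{sec:surgery}

In this section we show that $L$ has a Weinstein neighborhood which is large compared with the area of $\Sigma$. We then reglue this neighborhood, and show that linking with $L_i$ becomes a cohomology class.

\subsection{Large Weinstein neighborhoods}
Write $t$ for the fiber coordinate of $T^*S^1$ and $\nu$ for a covector on the round sphere $S^m$. Put
\[
B(r)=\{|t|\le r,\ |\nu|\le r\}\subset T^*S^1\times T^*S^m.
\]

\begin{lemma}\label{l:large}
Fix $M>0$. For all small $\epsilon$ there is a symplectic embedding of $B(M\epsilon)$ into the interior of $(W_i\setminus\mathcal N,\omega_\epsilon)$ which takes the zero section to $L_i$. The embeddings depend continuously on $\epsilon$.
\end{lemma}

\begin{proof}
On $\{|p|\le\frac12\}$ we have $\omega_\epsilon=d(\lambda_0+\Pi\,ds)$, where
\[
\Pi=\ell_i\,x\cdot y+p\,(\sigma|z|^2+\epsilon\kappa).
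\]
Hence $(s,p,x,y)\mapsto(s,x;\,\Pi\,ds-y\cdot dx)$ is a symplectic embedding into $T^*(S^1\times\R^m)$ which takes $L_i^0$ into the zero section. Its image contains the set
\[
\bigl\{|z|<1,\ |\Pi-\ell_i\,x\cdot y|\le\tfrac12(\sigma|z|^2+\epsilon\kappa)\bigr\}.
\]
The function $\sigma|z|^2+\epsilon\kappa$ is bounded below by a fixed positive multiple of $\epsilon+|z|^2$. So there is $c>0$, independent of $\epsilon$, such that the image contains all covectors of length at most $c(\epsilon+|x|^2)$ over points with $|x|\le\frac78$.

For $|x|\ge\frac34$ this chart does not depend on $\epsilon$, and neither does the symplectic form near the rest of $L_i$. By the relative form of Weinstein's neighborhood theorem, we may extend the chart along the rest of $L_i$ independently of $\epsilon$. Put $Q=S^1\times\{|x|\le\frac12\}\subset L_i$ and fix a metric on $L_i$. After decreasing $c$, we have a Weinstein neighborhood of $L_i$ which contains
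\begin{equation}\label{eq:size}
\text{all covectors of length}\le c\epsilon\text{ over }Q,\quad\text{and of length}\le c\text{ over }L_i\setminus Q.
\end{equation}

By construction $Q$ lies in a ball in $L_i$. Shrinking this ball, we find a diffeomorphism $\varphi\colon L_i\to S^1\times S^m$, independent of $\epsilon$, with $\|d\varphi\|\le c/(2M)$ on $Q$. Pullback by $\varphi$ takes $B(M\epsilon)$ to a set of covectors of length at most $c\epsilon$ over $Q$, and of length $O(\epsilon)$ elsewhere. By \eqref{eq:size}, this set lies in the Weinstein neighborhood when $\epsilon$ is small.
\end{proof}

Fix a compatible almost complex structure $J_*$ on $B(1)$. Let $c_*>0$ be a monotonicity constant for $\partial B(\frac34)$ which depends only on the data in $B(1)\setminus B(\frac12)$. Put
\[
r=2\epsilon a/c_*.
\]
By Lemma \ref{l:large} we may identify a neighborhood of $L_i$ with $B(2r)$. For $r'\le 2r$ we write $B_i(r')\subset W$ for the image of $B(r')$.

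Fiberwise scaling identifies $B(r)$ with $B(1)$ and multiplies areas by $r$. We say that $J$ is a \emph{barrier} if it agrees with the rescaled $J_*$ on every $B_i(r)\setminus B_i(\frac r2)$. For a barrier,
\begin{equation}\label{eq:barrier}
\text{every curve meeting }\partial B_i(\tfrac{3r}4)\text{ has area at least }c_*r=2\epsilon a.
\end{equation}

\subsection{Regluing}
We use the description of the generalized Luttinger surgery by Dehn twists, see \cite{Nemirovski}. Let $\tau$ be a symplectic Dehn twist of $T^*S^m$ supported in $\{|\nu|<\frac r4\}$, as in \cite{Seidel}. Define a symplectomorphism $\Phi$ of the shell $B(r)\setminus B(\frac r4)$ by
\[
\Phi=\mathrm{id}\ \text{ for }t\ge0,\qquad \Phi=\mathrm{id}\times\tau\ \text{ for }t\le 0.
\]
It is smooth, because $|\nu|>\frac r4$ at points of the shell with $t$ near $0$. For each $i$, remove $B_i(\frac r4)$ from $W$ and glue in a new copy of $B(r)$, identifying its shell with $B_i(r)\setminus B_i(\frac r4)$ by $\Phi$. This gives a symplectic manifold $(W',\omega'_\epsilon)$. The set
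\[
W^*=W\setminus\bigsqcup_iB_i(\tfrac r4)
\]
is an open subset of both $W$ and $W'$.

The complement of $B_i(r)$ in $W_i$ is a collar, so the surgery turns $W_i$ into another copy of $L_i\times D^n$. The manifold $W'$ is obtained from these copies by attaching handles of index $1$ and $2$. In particular, $W'$ is built from handles of index at most $n$.

Since $L$ has codimension $n\ge4$, the inclusions identify $H_2(W)=H_2(W^*)=H_2(W')$. We write $A$ for the generator of degree one. The map $q$ is constant near each $B_i(r)\cap L_i$, and is null-homotopic on $W_i$; so, up to homotopy, it also defines a map $W'\to\widehat\Sigma$, which has degree one on $A$.

\subsection{Linking classes}\label{ssec:linking}
The identification $W_i\cong L_i\times D^n$ gives projections
\[
F_i\colon W_i\to\R^n,\qquad G_i\colon W_i\to L_i\to S^m.
\]
The piece $W_i$ meets the rest of $W$ along $\{p=-1\}$, which is homotopy equivalent to a circle. Both $\R^n\setminus 0$ and $S^m$ are simply connected. So we may deform $F_i$ and $G_i$ near $\{p=-1\}$ to be constant there, without creating new zeros of $F_i$.

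Let $C_i$ be the preimage under $F_i$ of a generic ray from the origin, and let $D_i$ be the preimage under $G_i$ of a generic point. These are compact cooriented submanifolds of $W$, of codimension $m$, contained in $W_i$. Away from $\partial W$, the boundary of $C_i$ is $L_i$, and $D_i$ has no boundary. They define classes $[C_i],[D_i]\in H^m(W^*;\Z)$.

\begin{lemma}\label{l:linking}
There is an integer $k_i$ such that $[C_i]+k_i[D_i]$ extends to a class $\gamma_i\in H^m(W';\Z)$.
\end{lemma}

\begin{proof}
The shell is homotopy equivalent to $L_i\times S^m$, where the second factor is a meridian sphere $\delta$ of the zero section. A class of degree $m$ on the shell extends over $B(r)$ exactly when it vanishes on $\delta$. The classes $[C_i]$ and $[D_i]$ vanish on $W_j$ for $j\ne i$. So, by Mayer--Vietoris, we only need to choose $k_i$ so that $[C_i]+k_i[D_i]$ vanishes on $\Phi_*\delta$.

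Represent $\delta$ by the boundary of a cotangent fiber of $B(\frac r2)$. The map $\Phi$ moves only the face $\{t=-\frac r2\}$, which is a cotangent disk of $S^m$. The Dehn twist changes this disk by the class of the zero section, up to sign. Hence $\Phi_*\delta=\delta\pm[S^m]$. Now $[D_i]$ vanishes on $\delta$, which bounds in $W$, and takes the value $\pm1$ on $[S^m]$. So $[D_i]$ takes the value $\pm1$ on $\Phi_*\delta$, and $k_i$ exists.
\end{proof}

Let $Z_i$ be the disjoint union of $C_i$ and $|k_i|$ copies of $D_i$, with its natural map to $W_i$. The images of the $Z_i$ are pairwise disjoint.

\section{Trading boundary components for constraints}\label{sec:trade}

In this section we deform $J_0$ to a barrier and follow the curves of degree one.

\begin{definition}
Let $J$ be admissible and $I\subset\{1,\dots,h\}$. We write $\M_I(J)$ for the space of isomorphism classes of the following data:
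\begin{itemize}
\item a smooth connected Riemann surface $S$ of genus $g$, with one boundary circle $\partial_iS$ for each $i\in I$ and one interior marked point $\zeta_i$ for each $i\notin I$;
\item a $J$-holomorphic map $u\colon S\to W^\circ$ of degree one, with $u(\partial_iS)\subset L_i$;
\item for each $i\notin I$, a point of $Z_i$ which maps to $u(\zeta_i)$.
\end{itemize}
For a path $(J_t)_{t\in[0,1]}$ we write $\M_I$ for the corresponding parameterized space.
\end{definition}

Suppose there are $k$ marked points. Then $\chi(S)=\chi+k$, so by \eqref{eq:maslov} the index of $u$ is $(n-3)k$. Each marked point adds $2$ and each constraint subtracts $n-1$. Thus every $\M_I(J)$ has expected dimension zero.

\subsection{Transversality}

\begin{lemma}\label{l:transverse}
After a generic small admissible perturbation of $J$ supported over $U$, all spaces of curves of degree one with smooth domain are transversely cut out, and their evaluation maps at distinct interior points are transverse to any prescribed countable collection of submanifolds. The same holds for paths, relative to endpoints where it already holds.
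\end{lemma}

\begin{proof}
We adapt the standard argument of \cite[Chapter 3]{MSbook}. Let $u\colon S\to W^\circ$ have degree one. Since $\pi$ is holomorphic over $U$, the part of $u$ over $U$ is the graph of a single section. In particular $u$ has no automorphisms.

Consider the linearized equation, allowing variations of $J$ and of the complex structure of the pointed surface $S$, and those variations of $u$ which vanish at the marked points. We must show that it is surjective. Let $e$ annihilate its image. Admissible variations of $J$ produce arbitrary $(0,1)$-forms supported over $U$ with values in the vertical tangent bundle. Variations of the complex structure of $S$ produce arbitrary such forms with values in $du(TS)$. These two subbundles span $u^*TW$ over $U$, so $e$ vanishes on an open set. Away from the marked points $e$ solves the adjoint equation, so $e=0$ by unique continuation. The Sard--Smale theorem gives the result.
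\end{proof}

\subsection{Compactness}
An \emph{elliptic node} is a boundary circle which has shrunk to a point. Equivalently, it is a constant disk attached at an interior point which maps to $L$.

\begin{lemma}\label{l:compact}
A Gromov limit of elements of $\M_I$ has no degenerations other than elliptic nodes.
\end{lemma}

\begin{proof}
The domain of the limit is obtained from a smooth surface $S$ by collapsing disjoint circles and arcs. Each non-constant component has positive degree. So there is exactly one, it has degree one, and its genus is $g$.

Let $\widehat S$ be the closed surface obtained by capping the boundary circles of $S$ with disks. The non-constant component corresponds to a subsurface of $\widehat S$ of genus $g$, and the complement of such a subsurface is a union of disks. The $L_i$ are disjoint, so a collapsed arc has both ends on the same circle $\partial_iS$, and it closes up through the $i$-th cap to a circle in $\widehat S$. It follows that each collapsed circle or arc cuts off a planar piece of $S$ on which the limit map is constant.

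The boundary circle or marked point with label $i$ maps to $W_i$, and the $W_i$ are disjoint. So such a piece involves at most one label. If it is cut off by an arc, then it is a disk without marked points, which contradicts stability. If it is cut off by a circle, then it is either a disk with at most one marked point, which again contradicts stability, or an annulus around one boundary circle. The last case is an elliptic node.
\end{proof}

\subsection{Wall crossing}
We need the gluing theorem at an elliptic node. It says the following. Consider a transversely cut out curve, in a zero-dimensional parameterized moduli space, with an interior point constrained to lie on $L$. Then it is the limit of exactly one end of the one-dimensional moduli space in which that point is replaced by a boundary circle on $L$. See \cite[Section 4]{SOB} for $n=3$, and \cite[Section 6]{Liu} and \cite{HH} for gluing at elliptic nodes in all dimensions.

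\begin{proposition}\label{p:odd}
There is an admissible barrier $J_1$ with the following properties. All closed $J_1$-holomorphic curves of genus $g$ and degree one in $W^\circ$ are transversely cut out, and disjoint from every $B_i(\frac{3r}4)$. The space $\M_\varnothing(J_1)$ is transversely cut out and has an odd number of points.
\end{proposition}

\begin{proof}
Deform $J_0$ inside $\bigsqcup B_i(2r)$, through tame structures, to a barrier. Perturb this path over $U$ as in Lemma \ref{l:transverse}, keeping $J_0$ fixed, and call the result $(J_t)$. Then $J_1$ is still a barrier. By Proposition \ref{p:unique},
\[
\sum_I\#\M_I(J_0)=1.
\]

By \eqref{eq:barrier}, a $J_1$-holomorphic curve of degree one which meets $B_i(\frac{3r}4)$ lies inside it. This is impossible, since the zero section of a cotangent bundle is exact. In particular $\M_I(J_1)$ is empty for $I\ne\varnothing$.

Each $\M_I$ is a one-dimensional manifold. Its boundary consists of $\M_I(J_0)$, of $\M_I(J_1)$, and, for each $i\notin I$, of the set $\mathcal E_{I,i}$ where $\zeta_i$ is sent to $\partial C_i=L_i$. Configurations with two marked points sent to $L$ in this way have negative expected dimension, and do not occur. So by Lemma \ref{l:compact} the sets $\mathcal E_{I,i}$ are finite, and each non-compact end of $\M_I$ converges to a point of $\mathcal E_{I\setminus\{i\},i}$ for some $i\in I$. By the gluing theorem, each such point is the limit of exactly one end. Counting the boundary points of the compactification of $\M_I$, we find
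\[
\#\M_I(J_0)+\#\M_I(J_1)\equiv\sum_{i\notin I}\#\mathcal E_{I,i}+\sum_{i\in I}\#\mathcal E_{I\setminus\{i\},i}\pmod 2.
\]
When we sum over $I$, each set $\mathcal E_{I,i}$ appears twice on the right. Hence $\#\M_\varnothing(J_1)$ is odd.
\end{proof}

\section{Aspherical caps}\label{sec:caps}

Lisca and Mati\'c \cite{LiscaMatic} constructed concave fillings of Stein fillable contact manifolds by algebraic approximation. Conway and Etnyre \cite{ConwayEtnyre} and Lazarev \cite{Lazarev} reduced the general case to that one. In this section we follow their arguments while keeping track of a map to an auxiliary space. We then pass to a branched cover to remove spheres, as in \cite{Gompf}.

Recall that every continuous map from a Stein manifold to an Oka manifold is homotopic to a holomorphic map. Complex tori are Oka, and so are products of Oka manifolds \cite{Forstneric}.

\begin{proposition}\label{p:cap}
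Let $V$ be a compact connected almost complex $2n$-manifold, $n\ge3$, built from handles of index at most $n$. Let $\xi$ be a contact structure on $Y=\partial V$ in the induced almost contact class, and let $f\colon V\to T$ be a continuous map to a projective Oka manifold. Then there is a compact symplectic manifold $(K,\omega_K)$ with concave boundary $(Y,\xi)$ such that $X=V\cup_YK$ has the following properties.
\begin{enumerate}
\item $X$ is diffeomorphic to a smooth subvariety of an abelian variety $\mathcal A$.
\item The map $f$ extends to $X$.
\item There is a class $w\in H^2(X;\R)$ with $w|_V=0$ and $w|_K=[\omega_K]$, which is a positive multiple of the restriction of an integral class on $\mathcal A$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: reduction to a Stein domain.} By Eliashberg's existence theorem \cite[Chapter 13]{CE}, $V$ has a Weinstein structure in the given almost complex class. Let $\xi'$ be the contact structure it induces on $Y$. Let $\xi_{\mathrm{ot}}$ be the overtwisted contact structure in the common almost contact class of $\xi$ and $\xi'$ \cite{BEM}. By \cite[Theorem 8.6]{CMP} there are Weinstein structures on $Y\times[0,1]$ from $\xi_{\mathrm{ot}}$ to $\xi$, and from $\xi_{\mathrm{ot}}$ to $\xi'$.

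By \cite[Theorem 1.1]{Lazarev}, two smoothly trivial Weinstein cobordisms with the same negative end can be continued, by smoothly trivial Weinstein cobordisms, so that the results are Weinstein homotopic. (The common result is obtained by attaching both sets of handles to the negative end.) We thus obtain Weinstein structures $C$ and $C'$ on $Y\times[0,1]$, with negative ends $\xi$ and $\xi'$, and with the same contact structure on $Y\times\{1\}$.

Put $V^+=V\cup C'$. After a Weinstein homotopy, $V^+$ is a regular sublevel set of an exhausting strictly plurisubharmonic function on a Stein manifold which retracts to it \cite[Chapter 13]{CE}. We may assume that $f$ is holomorphic on this manifold. We will embed $V^+$ in a projective manifold $X_0$ with concave complement, and take $K=C\cup(X_0\setminus\operatorname{int}V^+)$. Then $X$ is diffeomorphic to $X_0$, by a diffeomorphism which is the identity on $V$ and on $X_0\setminus V^+$.

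\emph{Step 2: algebraic approximation.} By a theorem of Stout \cite[Theorem 1.6]{DLS}, a Runge neighborhood $\Omega$ of $V^+$ is biholomorphic to a Runge domain in a smooth affine variety $\mathcal Z$. In particular $V^+$ is holomorphically convex in $\mathcal Z$. By \cite[Theorem 1.1]{DLS}, after shrinking $\Omega$ and changing $f$ slightly, the graph of $f|_\Omega$ lies in an irreducible algebraic subvariety $\Gamma\subset\mathcal Z\times T$ of dimension $n$.

Let $\Gamma^\nu\to\mathcal Z'\to\mathcal Z$ be the Stein factorization of the projection from the normalization of $\Gamma$. Then $\mathcal Z'$ is affine and finite over $\mathcal Z$. The graph of $f$ lifts to a section of $\Gamma^\nu$ over $\Omega$, which is an open embedding because $\Gamma^\nu$ is normal. The map $\Gamma^\nu\to\mathcal Z'$ is an isomorphism near its image. So $\Omega$ is an open subset of $\mathcal Z'$, and $f$ is a rational map on $\mathcal Z'$ which is regular along $\Omega$. The set $V^+\subset\mathcal Z'$ is open and closed in the preimage of $V^+\subset\mathcal Z$, so it is holomorphically convex.

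By the Oka--Weil theorem for ideal sheaves \cite[Lemma 2.2]{DLS}, there is a regular function on $\mathcal Z'$ which is close to $1$ on $V^+$, and which vanishes wherever $\mathcal Z'$ is singular or $f$ is not regular. We remove its zero set, and rename the result $\mathcal Z$. Now $\mathcal Z$ is a smooth affine variety, $V^+\subset\mathcal Z$ is holomorphically convex, and $f\colon\mathcal Z\to T$ is a morphism.

\emph{Step 3: a branched cover.} Take a projective closure of $\mathcal Z$, and blow up at infinity until it is smooth and $f$ extends. The result $\overline{\mathcal Z}$ has an effective ample divisor with support $\overline{\mathcal Z}\setminus\mathcal Z$. So we may assume that $\overline{\mathcal Z}\subset\P^e$ and $\mathcal Z=\overline{\mathcal Z}\cap\C^e$.

Choose a finite surjective morphism $\psi\colon\mathcal A\to\P^e$ from an abelian variety. A non-empty open set of projective transformations moves the compact set $V^+\subset\C^e$ into a ball disjoint from the branch locus of $\psi$. By Kleiman's theorem \cite{Kleiman}, after a generic such transformation $\psi^{-1}(\overline{\mathcal Z})$ is smooth. Lift $V^+$ to it, and let $X_0\subset\mathcal A$ be the component containing the lift. This gives (1) and (2).

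\emph{Step 4: the K\"ahler form.} The preimage $\mathcal Z_0\subset X_0$ of $\mathcal Z$ is the complement of an ample divisor whose class is restricted from $\mathcal A$. So there is an exhausting function $\rho$ on $\mathcal Z_0$ such that $i\partial\bar\partial\rho$ extends to a K\"ahler form on $X_0$ in a multiple of this class.

The strictly pseudoconvex domain $V^+$ is holomorphically convex in $\mathcal Z_0$. Hence it is a regular sublevel set $\{\phi\le0\}$ of an exhausting strictly plurisubharmonic function $\phi$ on $\mathcal Z_0$. Subtract a constant from $\rho$ so that $\rho<-1$ on $V^+$. Choose $\beta>0$ so small that $|\beta\phi|<1$ on $\{\rho\le2\}$. On this set, replace $\rho$ by a regularized maximum of $\rho$ and $\beta\phi$. We obtain a K\"ahler form on $X_0$, in the same class, which equals $\beta\,i\partial\bar\partial\phi$ near $V^+$. So $X_0\setminus\operatorname{int}V^+$ has concave boundary. After rescaling it and inserting a piece of symplectization, we can glue it to $C$. The rescaled K\"ahler class is the class $w$ in (3).
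\end{proof}

The next lemma lets us extend cohomology classes of any degree by means of Proposition~\ref{p:cap}.

\begin{lemma}\label{l:oka}
For each $m\ge3$ there is a projective Oka manifold $T_m$ with the following property. If $V$ has the homotopy type of a complex of dimension at most $m+1$, then every class in $H^m(V;\Z)$ is, over $\Q$, pulled back by some map $V\to T_m$.
\end{lemma}

\begin{proof}
Let $T_m$ be the blowup of $\P^m$ along a smooth complete intersection of two cubics. Blowups of projective space along smooth subvarieties are Oka \cite{LT}.

The manifold $T_m$ is a smooth hypersurface of bidegree $(1,3)$ in $\P^1\times\P^m$. Its vanishing homology has the same rank as the primitive middle cohomology of the center of the blowup, which is non-zero. By Lefschetz theory the vanishing homology is spanned by spheres. So some map $S^m\to T_m$ is surjective on $H^m(\,\cdot\,;\Q)$. Finally, $K(\Z,m)$ has a cell structure with $(m+1)$-skeleton $S^m$, so every class in $H^m(V;\Z)$ is pulled back from $S^m$.
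\end{proof}

\section{Main results}\label{sec:main}

We now assemble the closed manifold.

\subsection{Non-vanishing of the invariant}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The surgery of Section \ref{sec:surgery} depends continuously on $\epsilon$. We may therefore regard $W'$ as a fixed manifold, with a fixed homotopy class of almost complex structures, fixed classes $\gamma_i$, and fixed collar $\mathcal N$. The contact structure $\xi$ on $Y=\partial W'$ lies in the induced almost contact class, because $\omega'_\epsilon$ is close to $\omega_0$ on $\mathcal N$.

Let $T_0$ be a product of $g$ elliptic curves. Compose $W'\to\widehat\Sigma$ with a map $\widehat\Sigma\to T_0$ which is an isomorphism on $H_1$. By Lemma \ref{l:oka}, choose for each $i$ a map $W'\to T_m$ from which $\gamma_i$ is pulled back over $\Q$. Together these give a map
\[
f\colon W'\to T_0\times T_m^{\,h}.
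\]
Apply Proposition \ref{p:cap} and put $X=W'\cup_YK$. This gives (3). After rescaling $\omega_K$ and inserting a piece of symplectization, we may assume that $\omega_K$ continues $\omega_0$ across $Y$. None of these choices depends on $\epsilon$.

Since $f$ extends to $X$, the classes $\gamma_i$ extend to $H^m(X;\Q)$. For the same reason there are classes $\theta_1,\dots,\theta_{2g}\in H^1(X;\Z)$ such that the matrix $\langle\theta_k\theta_l,A\rangle$ is the standard symplectic matrix, with $\langle\theta_1\theta_2,A\rangle=1$.

On $W^*$ the class of $\tilde\eta$ is $a\,\theta_1\theta_2$. So $\tilde\eta|_{\mathcal N}$ extends to a closed form $\eta_K$ on $K$ in the class $a\,\theta_1\theta_2$. For small $\epsilon$, the forms $\omega'_\epsilon$ on $W'$ and $\omega_K+\epsilon\eta_K$ on $K$ define a symplectic form $\omega^X_\epsilon$ on $X$. The restriction $H^1(W')\to H^1(Y)$ is onto, because $W'$ has handles of index at most $n$. So a class in $H^2(X;\R)$ is determined by its restrictions to $W'$ and $K$, and
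\[
[\omega^X_\epsilon]=w+\epsilon a\,\theta_1\theta_2.
\]
Both terms are pulled back from tori, so this class vanishes on $\pi_2(X)$. There are arbitrarily small $\epsilon$ for which $w/(\epsilon a)$ is integral. We choose such an $\epsilon$ and put $\omega=\omega^X_\epsilon/(\epsilon a)$. Then $[\omega]$ is integral and $\omega(A)=1$. By \eqref{eq:maslov}, $2c_1(A)=(n-3)(2g-2+h)$.

We prove (1). Let $J$ be any tame almost complex structure. Since $\omega(A)=1$, a stable map in class $A$ has exactly one non-constant component, and this component is simple. The classes $\theta_k$ pull back to it with non-degenerate cup product, so its normalization has genus at least $g$. If the stable map has arithmetic genus $g$ and no marked points, it can then have no nodes.

We prove (2), measuring areas with $\omega^X_\epsilon$. Choose a tame $J$ on $X$ as follows. Outside $\bigsqcup B_i(\frac r2)$ in $W$ it is the structure $J_1$ of Proposition \ref{p:odd}. On $K$ it is close to a fixed $\omega_K$-compatible extension of $J_0$. On the rest of the reglued pieces it is arbitrary.

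Consider a $J$-holomorphic curve of area $\epsilon a$ in $X$. By monotonicity, with a constant independent of $\epsilon$, it does not meet $K$ or the closure of $W\setminus W^\circ$. By \eqref{eq:barrier} it does not meet any $\partial B_i(\frac{3r}4)$. It cannot lie in a reglued copy of $B(r)$, which is exact. So it is a $J_1$-holomorphic curve of degree one in $W^\circ\setminus\bigsqcup B_i(\frac{3r}4)$.

Thus the moduli space of genus $g$ curves in $X$ in class $A$ is the transversely cut out space of closed curves in Proposition \ref{p:odd}. On the region containing these curves, $\gamma_i$ is represented by $C_i+k_iD_i$. These representatives are pairwise disjoint, so the constrained marked points cannot collide. Therefore $\GW_{g,A}(\gamma_1,\dots,\gamma_h)$ is a signed count of the points of $\M_\varnothing(J_1)$, and this number is odd.
\end{proof}

\subsection{Maps from a fixed domain}

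\begin{proof}[Proof of Corollary \ref{cor:bend}]
Take $X$ and $A$ as in Theorem \ref{thm:main}, with $h$ so large that
\begin{equation}\label{eq:h}
(n-3)h\ge d+(6g-6+2k)+2nk.
\end{equation}
Let $J$ be tame, and let $\M(J)$ be the space of unmarked genus $g$ curves in class $A$. By Theorem \ref{thm:main}(1), it is a compact metrizable space, and its universal curve is a surface bundle.

We first show that $\dim\M(J)\ge(n-3)h$. Choose generic structures $J^{(l)}$ converging to $J$. By Gromov compactness, the sets
\[
\M^{\ge l}=\M(J)\sqcup\bigsqcup_{l'\ge l}\M(J^{(l')})
\]
form a decreasing sequence of compact spaces with intersection $\M(J)$. Pull each $\gamma_i$ back to the universal curve, integrate over the fiber, and multiply the results. This defines compatible \v Cech cohomology classes of degree $(n-3)h$ on the spaces $\M^{\ge l}$. By Theorem \ref{thm:main}(2), they are non-zero on every $\M(J^{(l)})$. By the continuity of \v Cech cohomology, their restriction to $\M(J)$ is non-zero. This gives the bound on the dimension.

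Cover $\M(J)$ by finitely many closed sets over which the universal curve is topologically trivial. By the sum theorem for dimension \cite[Chapter III]{HW}, one of them, $\M'$, has dimension at least $(n-3)h$. Choose a trivialization over $\M'$ and $k$ disjoint constant sections. Recording the pointed domain and the images of the $k$ points gives a continuous map
\[
\M'\to\mathcal T_{g,k}\times X^k,
\]
where $\mathcal T_{g,k}$ is Teichm\"uller space, of dimension $6g-6+2k$. By Hurewicz's theorem on maps that lower dimension \cite[Chapter VI]{HW}, and by \eqref{eq:h}, some fiber has dimension at least $d$. This fiber embeds in the space of maps from one pointed surface $(S,\zeta_1,\dots,\zeta_k)$ with prescribed values $x_1,\dots,x_k$. That space is compact, since there are no holomorphic spheres to bubble off.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BEM} M.~S. Borman, Y.~Eliashberg, and E.~Murphy. Existence and classification of overtwisted contact structures in all dimensions. \emph{Acta Math.} 215 (2015).

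\bibitem{Borrelli} V.~Borrelli. New examples of Lagrangian rigidity. \emph{Israel J. Math.} 125 (2001).

\bibitem{CMP} R.~Casals, E.~Murphy, and F.~Presas. Geometric criteria for overtwistedness. \emph{J. Amer. Math. Soc.} 32 (2019). Numbering as in arXiv:1503.06221.

\bibitem{CE} K.~Cieliebak and Y.~Eliashberg. \emph{From Stein to Weinstein and back}. American Mathematical Society, 2012.

\bibitem{ConwayEtnyre} J.~Conway and J.~B. Etnyre. Contact surgery and symplectic caps. arXiv:1811.00387.

\bibitem{DLS} J.-P. Demailly, L.~Lempert, and B.~Shiffman. Algebraic approximations of holomorphic maps from Stein domains to projective manifolds. \emph{Duke Math. J.} 76 (1994).

\bibitem{SOB} T.~Ekholm and V.~Shende. Skeins on branes. arXiv:1901.08027.

\bibitem{bare} T.~Ekholm and V.~Shende. Counting bare curves. arXiv:2406.00890.

\bibitem{EGL} Y.~Eliashberg, S.~Ganatra, and O.~Lazarev. Flexible Lagrangians. \emph{Int. Math. Res. Not.} (2020).

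\bibitem{Forstneric} F.~Forstneri\v c. \emph{Stein manifolds and holomorphic mappings}. Second edition, Springer, 2017.

\bibitem{Gompf} R.~E. Gompf. Symplectically aspherical manifolds with nontrivial $\pi_2$. \emph{Math. Res. Lett.} 5 (1998).

\bibitem{HH} A.~Hirschi and K.~Hugtenburg. Open-closed Deligne--Mumford field theories: geometric foundations. arXiv:2501.04687.

\bibitem{HW} W.~Hurewicz and H.~Wallman. \emph{Dimension theory}. Princeton University Press, 1941.

\bibitem{Kleiman} S.~L. Kleiman. The transversality of a general translate. \emph{Compositio Math.} 28 (1974).

\bibitem{LT} F.~L\'arusson and T.~T. Truong. Algebraic subellipticity and dominability of blow-ups of affine spaces. \emph{Doc. Math.} 22 (2017).

\bibitem{Lazarev} O.~Lazarev. Maximal contact and symplectic structures. arXiv:1810.11728.

\bibitem{LiRuan} T.-J. Li and Y.~Ruan. Symplectic birational geometry. arXiv:0906.3265.

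\bibitem{LiscaMatic} P.~Lisca and G.~Mati\'c. Tight contact structures and Seiberg--Witten invariants. \emph{Invent. Math.} 129 (1997).

\bibitem{Liu} C.-C.~M. Liu. Moduli of $J$-holomorphic curves with Lagrangian boundary conditions and open Gromov--Witten invariants for an $S^1$-equivariant pair. arXiv:math/0210257.

\bibitem{Luttinger} K.~M. Luttinger. Lagrangian tori in $\R^4$. \emph{J. Differential Geom.} 42 (1995).

\bibitem{MSsurvey} D.~McDuff and D.~Salamon. A survey of symplectic $4$-manifolds with $b^+=1$. \emph{Turkish J. Math.} 20 (1996).

\bibitem{MSbook} D.~McDuff and D.~Salamon. \emph{$J$-holomorphic curves and symplectic topology}. Second edition, American Mathematical Society, 2012.

\bibitem{Milnor} J.~Milnor. On the existence of a connection with curvature zero. \emph{Comment. Math. Helv.} 32 (1958).

\bibitem{Mori79} S.~Mori. Projective manifolds with ample tangent bundles. \emph{Ann. of Math.} 110 (1979).

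\bibitem{Mori82} S.~Mori. Threefolds whose canonical bundles are not numerically effective. \emph{Ann. of Math.} 116 (1982).

\bibitem{Nemirovski} S.~Nemirovski. Lagrangian Klein bottles in $\R^{2n}$. arXiv:0712.1760. The description by Dehn twists is in the first version.

\bibitem{Ruan} Y.~Ruan. Surgery, quantum cohomology and birational geometry. arXiv:math/9810039.

\bibitem{Seidel} P.~Seidel. A long exact sequence for symplectic Floer cohomology. \emph{Topology} 42 (2003).

\bibitem{Sikorav} J.-C. Sikorav. Some properties of holomorphic curves in almost complex manifolds. In \emph{Holomorphic curves in symplectic geometry}, Birkh\"auser, 1994.

\bibitem{Taubes} C.~H. Taubes. $\mathrm{SW}\Rightarrow\mathrm{Gr}$: from the Seiberg--Witten equations to pseudo-holomorphic curves. \emph{J. Amer. Math. Soc.} 9 (1996).

\bibitem{Wu} J.~Wu. Aspherical symplectic manifolds with positive first Chern degree. arXiv:2610.34998.

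\end{thebibliography}

\end{document}
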